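\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\rem}{\noindent{\bf Remark}. }
\newcommand{\rems}{\noindent{\bf Remarks}. }
\newcommand{\prt}[1]{\medskip\noindent\textbf{Part #1:}}
\newcommand{\done}{\hfill$\blacksquare$\bigskip}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\hs}{\hspace{1cm}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sq}{\square}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}
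\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sP}{\mathsf{P}}

\begin{document}

\title{The Wightman axioms for QED in d=3}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct quantum electrodynamics with massive fermions in d=3, in infinite volume, with no ultraviolet cutoff, and for every value of the charge. The model is first constructed on a sphere, and then the radius is sent to infinity along a subsequence. Almost every pure phase of the limit satisfies all the Osterwalder-Schrader axioms, so that the field strength is a Wightman field. This field is not a generalized free field, and it creates a massless photon. At short distances its source has the two point function of the free Dirac current. The main tool is a decomposition of the fermion determinant into gauge invariant pieces which are strictly localized on each scale.
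\end{abstract}

\section{Introduction}

Our subject is Euclidean quantum electrodynamics (QED) in dimension $d=3$, with $n_f\geq 1$ species of four component fermions of mass $m>0$ and charge $e>0$. Formally it has the partition function
\be \label{formal}
\mathsf{Z}=\int \exp\Big(-\frac12\|dA\|^2-\langle\bar\psi,(\gamma\cdot\nabla_{eA}+m)\psi\rangle\Big)\ D\bar\psi\ D\psi\ DA .
\ee
The problem is to give this a meaning on all of $\bbR^3$, and to show that the result is a relativistic quantum field theory with interaction.

Dimock has analyzed (\ref{formal}) on a toroidal lattice by Balaban's renormalization group. He treated bounded fields in \cite{Dim18}, and multiscale propagators, determinants, and minimizers in \cite{Dim20}. In \cite{Dim22a} he deduced that for small $e$ and fixed volume the relative partition function has upper and lower bounds independent of the lattice spacing. Correlation functions and the infinite volume limit were left open. The latter is singled out in \cite{Dim22a}, \cite{Dim22b} as a difficult problem, the photon being massless, and we know of no subsequent solution. For fermions in $d=2$ see \cite{FS76}, \cite{FMR26}. For scalar matter see \cite{BFS}, \cite{BCHZ26} in $d=2$ and \cite{Bal82}, \cite{Kin86} in $d=2,3$.

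In this paper we remove both cutoffs, with no restriction on $e$. In place of a toroidal lattice we use the round sphere $\bbS_R$ of radius $R\geq 10$. Its symmetry group $O(4)$ turns into the full Euclidean group as $R\to\infty$. Spheres were used in this way for scalar fields in \cite{Zah17}, \cite{DDJ23}.

The model is defined as follows. We can take $\gamma\cdot\nabla_A=\mathrm{diag}(iD_A,-iD_A)$ where $D_A$ is the self-adjoint Dirac operator on two component spinors. Then the fermion integral is $\det(D_{eA}^2+m^2)^{n_f}$. Fix a smooth even function $0\leq\vt\leq1$ with $\vt(t)=1$ for $|t|\leq\frac12$ and $\vt(t)=0$ for $|t|\geq1$, and put
\be \label{phi}
\phi_j(\la)=-n_f\int_{\bbR}\big(1-\vt(2^jt)\big)\,e^{-m|t|}\,e^{i\la t}\ \frac{dt}{|t|}\hs j\in\mathbb{Z}.
\ee
These are even Schwartz functions, and $\phi_j(\la)-\phi_j(0)\to n_f\log(1+\la^2/m^2)$ as $j\to\infty$. So the logarithm of the relative determinant, with a proper time regularization, is
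\be \label{Gamma}
\Ga(F)=\lim_{j\to\infty}\Tr\big(\phi_j(D_A)-\phi_j(D_0)\big)\hs F=dA .
\ee
We will see that the limit exists for all $F$ in the space $\cH$ of real, closed, square integrable two-forms, and that it does not depend on $\vt$.

The free Maxwell field is the Gaussian measure $\mu$ over $\cH$ with unit covariance. For a two-form $f\in L^2$ we write $F(f)$ for the pairing of $F$ with the projection of $f$ on $\cH$. Let $\De\geq0$ be the Hodge Laplacian, $|p|=\De^{1/2}$, and $M_N=\vt(|p|/N)$. The cutoff theory is the probability measure
\be \label{measure}
d\nu_{R,N}(F)=\mathsf{Z}_{R,N}^{-1}\exp\big(\Ga(eM_NF)\big)\ d\mu(F).
\ee
There is no mass or charge counterterm. If $\theta$ is a reflection, a $\theta$-invariant measure $\nu$ is called \emph{reflection positive} if $\int\overline{G(\theta F)}G(F)\,d\nu\geq0$ whenever $G\in L^2(\nu)$ depends only on the $F(f)$ with $f$ supported on one side of the mirror.

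\begin{thm} \label{thm1} (the sphere) Let $e,m>0$ and $R\geq10$. As $N\to\infty$ the joint distributions and moments of the $F(f)$ under $\nu_{R,N}$ converge. The limit $\nu_R$ is $O(4)$ invariant and reflection positive, and for all $f\in L^2$
\be \label{dom}
\int e^{F(f)}\,d\nu_R\leq e^{\frac12\|f\|^2}.
\ee
\end{thm}

By stereographic projection we regard $\nu_R$ as a measure on two-forms on $\bbR^3$. The main result is the following.

\begin{thm} \label{thm2} (infinite volume) Let $e,m>0$. Every sequence $R\to\infty$ has a subsequence along which $\nu_R$ converges, with all moments, to a Euclidean invariant measure $\nu_\infty$ on closed tempered two-forms. Let $\nu_\infty=\int\nu_\om\,d\sP(\om)$ be the decomposition of any such limit into pure phases, that is into measures ergodic under translations. For almost every $\om$ the measure $\nu=\nu_\om$ has the following properties.
\begin{enumerate}
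\item (axioms) It is Euclidean invariant, reflection positive, and mixing under translations, and it satisfies (\ref{dom}). Its moments are the Schwinger functions of a field $F_{\mu\nu}$ which satisfies the Wightman axioms with a unique vacuum.
\item (current) Let $a_1,a_2$ be smooth one-forms with disjoint compact supports, and let $a^\ell(x)=\ell^{-1}a(x/\ell)$. Then with $z=x-y$
\be \label{JJ}
\lim_{\ell\to0}\int F(da_1^\ell)F(da_2^\ell)\,d\nu=\frac{n_fe^2}{4\pi^2}\int\!\!\int a_{1,\mu}(x)\,\frac{\de_{\mu\nu}|z|^2-2z_\mu z_\nu}{|z|^6}\,a_{2,\nu}(y)\ dx\,dy .
\ee
\item (photon) There are a constant $0<Z<1$ and a positive measure $\rho$ on $(0,\infty)$ of mass $1-Z$ such that for closed $f$
\be \label{KL}
\int F(f)^2\,d\nu=\big(f,c(|p|)f\big)\hs c(p)=Z+\int\frac{p^2}{p^2+s}\,d\rho(s).
\ee
In particular the theory contains a massless particle.
\item (interaction) The measure is not Gaussian, and the Wightman field is not a generalized free field.
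\end{enumerate}
\end{thm}

\rems
\begin{enumerate}
\item By Maxwell's equation $F(da)$ is the electric current smeared with $a$. The kernel in (\ref{JJ}) is the two point function of the current for free massless fermions. The constant $Z$ is the field strength renormalization, and $Z>0$ says that the fermions screen a charge only partially, however large $e$ is.
\item We do not prove that the infinite volume limit is unique, nor that it is also the limit of the lattice theories of \cite{Dim20}. We treat the field strength and the current, and do not construct charged fields on Minkowski space.
\end{enumerate}

The strategy is this. A dyadic decomposition in $t$ of (\ref{phi}) writes $\Ga$ as a sum over cells of all sizes $\ell$. By finite propagation speed each term depends only on $F$ near its cell. This is the device of \cite{CGT82}, \cite{Bau13}, and it takes the place of the polymer expansion for the determinant in \cite{Dim20}. As there, we pass to a local gauge in which the potential is bounded by the field strength, and we distinguish large and small fields. The running coupling constant is $e\ell^{1/2}$. We absorb the quadratic part of $\Ga$ in the Gaussian measure. By Furry's theorem the remainder is of fourth order in small field cells, and it grows at most quadratically in large field cells. This is enough for Talagrand's inequality to bound its exponential, with no cluster expansion. The last step is close to the variational method of \cite{BG20}. Estimating a fermion determinant by trace ideal methods goes back to \cite{Sei75}.

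In section 2 we prove the estimates on the determinant. In section 3 we remove the ultraviolet cutoff, both for $M_N$ and for a second cutoff adapted to a reflection. In section 4 we use the second cutoff to prove reflection positivity, and deduce (\ref{dom}). In section 5 we prove Theorem \ref{thm2}.
\bigskip

\textbf{Notation}:
\begin{enumerate}
\item The letter $C$ stands for various constants. They may depend on $e,m,n_f,\vt$ and on fixed exponents, but not on $N$, $R$, or the scale. Any further dependence is shown by a subscript.
\item $\|\cdot\|_q$ is the $L^q$ norm on space-time, and $\|\cdot\|$ is the $L^2$ norm or the operator norm. The Schatten norms are $\|\cdot\|_{[q]}$. For a random operator $\|X\|_{L^q}=(\E\|X\|^q)^{1/q}$. For $\eta\in\cS(\bbR)$ we denote by $\|\eta\|_{\cS}$ a Schwartz norm of a fixed high order.
\item $1_X$ is multiplication by the characteristic function of $X$, and $\Vol$ is the volume of $\bbS_R$. Gauge invariant quantities are written as functions of either $A$ or $dA$.
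\end{enumerate}

\section{The fermion determinant}

\subsection{the sphere} \label{sphere}

Identify $\bbS_R$ with $SU(2)$, and use the orthonormal frame $\pa_a\psi(x)=R^{-1}\frac{d}{dt}\psi(xe^{it\si_a})|_{t=0}$ where $\si_a$ are the Pauli matrices. Spinors are functions with values in $\mathbb{C}^2$, and
\be
D=D_0=-i\sum_a\si_a\pa_a+\frac{3}{2R}\hs D_A=D+\si(A)\hs\si(A)=\sum_a\si_aA_a .
\ee
The Sobolev spaces $H^s$ of spinors are defined by $(1+D^2)^{s/2}$. For $j\geq0$ let $P_{\leq j}$ be the spectral projection on $|D|\leq2^j$. Put $P_{>j}=1-P_{\leq j}$, $P_0=P_{\leq0}$, and $P_j=P_{\leq j}-P_{\leq j-1}$. The Landau gauge potential of $F\in\cH$ is $A(F)=d^*\De^{-1}F$. We collect some standard facts.

\medskip\noindent(a.) \emph{Scaling.} If lengths are divided by $\ell$, with differential forms held fixed, then $R$, $D_A$, $|p|$, $\|F\|^2$, $\|A\|^2$ become $R/\ell$, $\ell D_A$, $\ell|p|$, $\ell\|F\|^2$, $\ell^{-1}\|A\|^2$. For $\ell\leq1$ we call this scaling up.

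\medskip\noindent(b.) \emph{Spectra.} $D$ has eigenvalues $\pm(k+\frac32)/R$, $k\geq0$, with multiplicity $(k+1)(k+2)$. The components of the eigenspinors are spherical harmonics of degree $k$ or $k+1$. On $\cH$ the operator $|p|$ has eigenvalues $k/R$, $k\geq2$, with multiplicity $2(k^2-1)$. Its eigenspaces are inequivalent irreducible representations of $O(4)$, so an invariant symmetric operator on $\cH$ is a function of $|p|$. For a function $v$ and $q\geq2$ the Araki-Lieb-Thirring inequality \cite{Ara90} gives
\be \label{ALT}
\|v\,\eta(D_A)\|_{[q]}^q\leq\Tr\big(|v|^q|\eta(D_A)|^q\big)\hs\|vP_{\leq j}\|_{[q]}\leq C2^{3j/q}\|v\|_q .
\ee
The second bound follows from the first since $\tr P_{\leq j}(x,x)$ is constant.

\medskip\noindent(c.) \emph{Sobolev inequalities.} The bounds
\be \label{sob}
\|A(F)\|_6+\|\pa A(F)\|\leq C\|F\|\hs\|\psi\|_6+\|\pa\psi\|\leq C\|D\psi\|
\ee
are scale invariant and hence uniform in $R$. By interpolation $H^{1/3}\subset H^{1/4}\subset L^{12/5}$, so $\si(a)$ maps $H^{1/3}$ to $H^{-1/3}$ with norm at most $C\|a\|_6$. For real $A\in L^6$ the operator $D_A$ is self-adjoint on $H^1$. Its resolvent is in the Schatten class of order 4, and depends smoothly on $A$ in that norm. All our potentials are real and in $L^6$.

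\medskip\noindent(d.) \emph{Locality.} Since $[D_A,\vp]=-i\si(d\vp)$, the group $e^{itD_A}$ propagates with unit speed. So if $\hat\eta$ has support in $[-r,r]$, then $1_X\eta(D_A)$ depends only on $A$ within distance $r$ of $X$. By gauge covariance its trace depends only on $dA$ in any ball containing this neighborhood.

\medskip\noindent(e.) \emph{Local gauges.} On a ball $B$ of radius $r\leq R$ a closed form $h$ has a potential with $|a(x)|\leq C\int_B|h(y)|\,d(x,y)^{-2}dy$. This is the averaged Poincar\'e lemma of \cite{IL93}, section 4, in normal coordinates. We extend $a$ by zero and have
\be \label{gauge}
\|a\|_6\leq C\|1_Bh\|\hs\|a\|_\infty\leq Cr\|1_Bh\|_\infty .
\ee
On the whole sphere $\|A(h)\|_\infty\leq CR\|h\|_\infty$.

\medskip\noindent(f.) \emph{Symmetries.} Charge conjugation $\psi\to\si_2\bar\psi$ is antiunitary, commutes with $1_X$, and takes $D_A$ to $D_{-A}$. So $\Tr 1_X\eta(D_A)$ is even in $A$ for real $\eta$. Rotations lift to unitary operators on spinors. The reflection $\theta x=-x^{-1}$ exchanges the hemispheres $\bbS_\pm=\{\pm\tr x>0\}$, and it acts on forms by pullback. It lifts to the self-adjoint unitary operator $(\Theta\psi)(x)=ix^{-1}\psi(\theta x)$, and a direct computation gives
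\be \label{Theta}
\Theta D_A\Theta=-D_{\theta A}.
\ee
On the equator $\Theta$ is multiplication by $\si(n)$, where $n$ is the outward normal of $\bbS_+$. Thus $\Tr\eta(D_A)$ is $O(4)$ invariant for even $\eta$.

\subsection{local traces}

In this subsection and the next we work on the unit scale. The $B_r$ are concentric balls of radius $r$, and $\sq$ is a measurable subset of $B_1$. We measure the number of fermion states in $X$ with energy up to $\ell^{-1}$ by
\be
\cN_\ell(X,A)=\Tr\,1_X(1+\ell^2D_A^2)^{-5}.
\ee
It is additive in $X$, and it increases as $\ell$ decreases. Also $|\Tr1_X\eta(\ell D_A)|\leq C\|\eta\|_{\cS}\,\cN_\ell(X,A)$.

\begin{lem} \label{trace}
Let $A$ depend affinely on $\tau\in\bbR^2$ and let $G=(D_A-i)^{-1}$. Suppose that at some point $\tau$ we have $\|\pa_\tau^\al G\|\leq C$ and $\|1_{B_2}\pa_\tau^\al G\|_{[10]}\leq\beta$ for $|\al|\leq4$. Then at this point, for $|\al|\leq4$,
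\be
\cN_1(\sq,A)\leq C\beta^{10}\hs|\pa_\tau^\al\Tr1_\sq\eta(D_A)|\leq C\|\eta\|_{\cS}\,\beta^{10}.
\ee
\end{lem}

\pr If $v$ is a bounded matrix function and $\vp$ is smooth and equal to one on its support, then
\be
vG^k=(vG)\,\vp G^{k-1}+(vG)\,[D,\vp]G^{k}.
\ee
Iterate this with cutoffs of increasing supports inside $B_2$. Then $1_\sq G^{10}$ becomes a finite sum of terms $(v_1G)\cdots(v_{10}G)G^r$, where the $v_i$ are bounded, supported in $B_2$, and independent of $A$. By H\"older's inequality $\|\pa^\al_\tau(1_\sq G^{10})\|_{[1]}\leq C\beta^{10}$. The first bound follows since $(1+D_A^2)^{-5}$ is $G^{10}$ times a unitary operator.

A Schwartz function of $\la$ is a smooth function of $(\la+i)/(\la-i)$ on the circle. Its Fourier series gives $\eta(D_A)=G^{10}\sum_{k\in\mathbb{Z}}c_k(1+2iG)^k$ with $|c_k|\leq C\|\eta\|_{\cS}(1+|k|)^{-6}$. Since $1+2iG$ is unitary, the derivatives of its $k$-th power up to order four are bounded by $C(1+|k|)^4$. This gives the second bound. \done

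\rem Let $a$ be bounded and apply the lemma to $A+\tau a/\|a\|_\infty$ for $|\tau|\leq\|a\|_\infty$. By the resolvent identity and (\ref{ALT}) we can take $\beta=C(1+\|a\|_\infty)\cN_1(B_2,A)^{1/10}$. Hence
\be \label{second}
\Big|\Tr1_\sq\Big(\eta(D_{A+a})+\eta(D_{A-a})-2\eta(D_A)\Big)\Big|\leq C\|\eta\|_{\cS}\|a\|_\infty^2(1+\|a\|_\infty)^{10}\cN_1(B_2,A).
\ee

\subsection{small fields}

As $N\to\infty$ the potential becomes a distribution of order just below $-\frac12$. We need a notion of size which survives this limit. For a potential $w$ let $V=\si(w)$ and $S=(D-i)^{-1}$, and define
\be \label{size}
\begin{split}
&X_j=P_{\leq j}VP_{\leq j}\hs Y_j=P_{\leq j}V\,P_{>j}S\,VP_{\leq j}\\
&[w]=\sup_j2^{-3j/5}\|X_j\|+\sup_j\big(2^{-j/5}\|Y_j\|\big)^{1/2}\\
&d(w,w')=\sup_j\big(2^{-3j/5}\|X_j-X_j'\|+2^{-j/5}\|Y_j-Y_j'\|\big).
\end{split}
\ee
Note that $[tw]=|t|[w]$. For a real Schwartz function $\eta$ let $\Phi(A)=\Tr1_\sq\eta(D_A)$. Let $\Phi^{(2)}$ be the quadratic term in its Taylor series at zero, and put $\Phi^{\rm rem}=\Phi-\Phi(0)-\Phi^{(2)}$.

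\begin{lem} \label{small}
For all potentials $w,a$
\be \label{small1}
|\Phi^{(2)}(w+a)-\Phi^{(2)}(w)|\leq C\|\eta\|_{\cS}\big([w]+\|a\|_6\big)\|a\|_6 .
\ee
There is a constant $c_1>0$ such that if $[w],[w'],\|a\|_6\leq c_1$, then $\cN_1(\sq,w+a)\leq C$ and
\be \label{small2}
|\Phi^{\rm rem}(w+a)-\Phi^{\rm rem}(w)|\leq C\|\eta\|_{\cS}\big([w]+\|a\|_6\big)^3\|a\|_6
\ee
\be \label{small3}
\|(D_w-i)^{-1}-(D_{w'}-i)^{-1}\|\leq C\,d(w,w').
\ee
\end{lem}

\rem The proof is a version of the paracontrolled construction of random operators \cite{GIP15}, \cite{AC15}, \cite{MM21}. We write it as a factorization, in the manner of \cite{LS19}.
\bigskip

\pr Split $V=V^\uparrow+V^0+V^\downarrow$, where these are the sums of the blocks $P_kVP_l$ over $k>l$, $k=l$, and $k<l$. Let $\Xi=V^\downarrow SV^\uparrow$. This makes sense on $H^1$, since $\|VP_l\|\leq C2^{l/2}\|w\|_6$ implies that $V^\uparrow$ maps $H^1$ to $L^2$. With $j=\max(k,l)$ we have $P_kVP_l=P_kX_jP_l$ and $P_k\Xi P_l=P_kY_jP_l$. Now sum the blocks using $\frac35<\frac23$ and $\frac15<\frac13$. We find that
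\be
SV^\uparrow:H^{1/3}\to H^{1/3}\hs V^\downarrow S:H^{-1/3}\to H^{-1/3}\hs V^0:H^{1/3}\to H^{-1/3}
\ee
have norms at most $C[w]$, and that $\Xi:H^{1/3}\to H^{-1/3}$ has norm at most $C[w]^2$. On $H^1$ there is the identity
\be
D_{zw+ta}-i=(1+zV^\downarrow S)(D-i)(1+zSV^\uparrow)+\mathcal{V}\hs\mathcal{V}=zV^0-z^2\Xi+t\si(a).
\ee
If $|z|[w]$ and $|t|\|a\|_6$ are at most $2c_1$ and $c_1$ is small, it follows that
\be \label{factor}
(D_{zw+ta}-i)^{-1}=(1+\tilde S\mathcal{V})^{-1}\tilde S\hs\tilde S=(1+zSV^\uparrow)^{-1}S(1+zV^\downarrow S)^{-1}.
\ee
The inverses are Neumann series. So the right side is analytic for complex $z,t$ in this polydisc, and it is bounded by $C$ as an operator from $H^{-1/3}$ to $H^{1/3}$. The same block estimates applied to differences give (\ref{small3}).

By (\ref{ALT}) we have $\|1_{B_2}(1+D^2)^{-1/6}\|_{[10]}\leq C$. Hence by Cauchy's bounds Lemma \ref{trace} applies, with $\beta=C$, to the potential $\tau_1w/[w]+\tau_2a/\|a\|_6$ for $|\tau_1|,|\tau_2|\leq c_1$. This bounds $\cN_1$. It also shows that $\Phi$, as a function of $\tau$, has derivatives up to order four bounded by $C\|\eta\|_{\cS}$. The second derivatives at zero give (\ref{small1}). Since $\Phi$ is even, $\Phi^{\rm rem}$ vanishes to fourth order at zero. Thus $|\pa\Phi^{\rm rem}/\pa\tau_2|\leq C\|\eta\|_{\cS}|\tau|^3$, and integration in $\tau_2$ gives (\ref{small2}). \done

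\subsection{multiscale decomposition}

Let $\eta_j=\phi_{j+1}-\phi_j$. Its Fourier transform has support in $2^{-j-2}\leq|t|\leq2^{-j}$, and for $j\geq0$ the functions $\eta_j(2^j\,\cdot)$ are bounded in $\cS(\bbR)$.

For $j\geq0$ and $\ell=2^{-j}$ choose a maximal $\ell$-separated subset of $\bbS_R$. Let $\pi_j$ be the partition into the corresponding Voronoi cells. For $\sq\in\pi_j$ let $B_r(\sq)$ be the closed ball of radius $r\ell$ about its center. Then $\sq\subset B_1(\sq)$, there are at most $C\ell^{-3}\Vol$ cells, and for fixed $r$ the $B_r(\sq)$ have bounded overlap. Define
\be
\Ga(\sq,F)=\Tr1_\sq\big(\eta_j(D_A)-\eta_j(D)\big)=\Ga^{(2)}(\sq,F)+U(\sq,F)
\ee
where $\Ga^{(2)}$ is the quadratic Taylor term. These depend only on $F$ in $B_3(\sq)$. Their sums over $\sq\in\pi_j$ are denoted $\Ga_j,\Ga_j^{(2)},U_j$.

Suppose now that $F=W+h$ with $W,h\in\cH$. Later $W$ will be Gaussian and $h$ will be a shift. For a cell $\sq$ of size $\ell$ scale up to the unit scale. Let $\chi$ be a fixed smooth cutoff equal to one on $B_3$ and supported in $B_4$, and put $\sw_\sq=[\chi A(W)]$. In the original units put $\sh_\sq=\ell^{1/2}\|1_{B_5(\sq)}h\|$. We say that $\sq$ is \emph{small} if
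\be \label{smalldef}
\sw_\sq\leq c_0\hs\textrm{and}\hs\ell^{1/2}\|1_{B_3(\sq)}h\|\leq c_0
\ee
and \emph{large} otherwise. By (\ref{gauge}), after scaling up $F$ has a potential $w+a$ on $B_3$ with $[w]=\sw_\sq$ and $\|a\|_6\leq C\sh_\sq$. We fix $c_0$ so that $[w],\|a\|_6\leq c_1$ for small cells. Finally for $\sq\in\pi_j$ let
\be
\sn_\sq=\textrm{ the number of cells }\sq'\textrm{ in }\pi_j,\pi_{j+1},\dots\textrm{ which meet }\sq\textrm{ and have }\sw_{\sq'}>c_0 .
\ee

\subsection{large fields}

We count states by a stopping time argument of the kind used in \cite{Fef83}.

\begin{lem} \label{dos}
For every cell $\sq$ of size $\ell$ we have $\cN_\ell(\sq,W+h)\leq C(1+\sn_\sq+\sh_\sq^{3/2})$.
\end{lem}

\pr First let $\sq$ be small, and scale up. Convolve $(1+\la^2)^{-5}$ with a nonnegative Schwartz function of integral one whose Fourier transform has support in $[-1,1]$. The result is bounded above and below by multiples of $(1+\la^2)^{-5}$, and locality applies to it. Hence $\cN_1(\sq,W+h)\leq C\cN_1(\sq,w+a)\leq C$ by Lemma \ref{small}.

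Now let $\sq\in\pi_j$ be arbitrary, with $\sn_\sq<\infty$. If $\sq'\in\pi_{j+k}$ meets $\sq$ then $B_3(\sq')\subset B_5(\sq)$. So at most $C\min(8^k,2^{-k}\sh_\sq^2)$ such cells violate the second condition in (\ref{smalldef}). Summing over $k\geq0$, the number $n$ of large cells in $\pi_j,\pi_{j+1},\dots$ which meet $\sq$ is at most $\sn_\sq+C\sh_\sq^{3/2}$.

For each $x\in\sq$ go through the cells of $\pi_j,\pi_{j+1},\dots$ containing $x$, and select the first which is small. The selected cells cover $\sq$. Each is either $\sq$ itself, or meets one of the $n$ large cells of twice its size. So there are at most $1+Cn$ of them. For a selected cell $\sq'$ of size $\ell'$ we have $\cN_\ell(\sq',W+h)\leq\cN_{\ell'}(\sq',W+h)\leq C$, and we add these bounds. \done

The next estimate is the basis for everything that follows.

\begin{lem} \label{key}
For every cell and all $W,h\in\cH$
\be
|U(\sq,W+h)-U(\sq,W)|\leq C\big(\sw_\sq^3\sh_\sq+\sh_\sq^2+\sn_\sq\big).
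\ee
\end{lem}

\pr For a small cell this is (\ref{small2}), since then $\|a\|_6^4\leq C\sh_\sq^2$. For a large cell we estimate $\Ga$ and $\Ga^{(2)}$ separately, by Lemma \ref{dos} and (\ref{small1}). This gives $C(1+\sn_\sq+\sh_\sq^2+\sw_\sq\sh_\sq)$. Now either $\sw_\sq>c_0$, in which case $\sn_\sq\geq1$, or else $\sw_\sq\leq c_0<\sh_\sq$. In both cases the terms $1$ and $\sw_\sq\sh_\sq$ are bounded by the right side. \done

\begin{lem} \label{exist}
The limit (\ref{Gamma}) exists and is continuous, even, and $O(4)$ invariant on $\cH$. For $j\geq0$
\be \label{quad}
|\Ga_j^{(2)}(F)|\leq C\min\big(2^{-j}\|F\|^2,\ 2^j\||p|^{-1}F\|^2\big).
\ee
\end{lem}

\pr Take $W=0$ in (\ref{small1}) and Lemma \ref{key}, and sum over cells. This bounds $\Ga_j^{(2)}(F)$ and $\Ga_j(F)$ by $C2^{-j}\|F\|^2$. So (\ref{Gamma}) converges uniformly on bounded sets. The same bound applies to the difference of the $\phi_j$ for two choices of $\vt$, so the limit does not depend on this choice.

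If $\psi_\la$ is an eigenbasis for $D$, the quadratic term of $\Tr\eta(D_a)$ is
\be \label{pert}
\frac12\sum_{\la,\la'}\frac{\eta'(\la)-\eta'(\la')}{\la-\la'}\,|\langle\psi_\la,\si(a)\psi_{\la'}\rangle|^2=\cO\big(\|\eta\|_{\cS}\|a\|^2\big).
\ee
Here we bounded the divided difference by $C\|\eta\|_{\cS}((1+\la^2)^{-2}+(1+\la'^2)^{-2})$ and used (\ref{ALT}). Scaling up, and using $\|A(F)\|=\||p|^{-1}F\|$, we get the second bound in (\ref{quad}). \done

\section{The ultraviolet limit}

\subsection{Gaussian fields}

Let $W$ be a centered Gaussian vector in $\cH$ whose covariance $C_W$ has finite rank. We say that $W$ has \emph{type} $(g,b)$ if $C_W\leq g^2$, and if there is an $O(4)$ invariant finite rank operator $0\leq C'\leq g^2$ with
\be \label{type}
\big\||p|^{-1}(C_W-C')|p|^{-1}\big\|_{[4/3]}\leq g^2b .
\ee
For an invariant field we can take $b=0$. Scaling up changes the type to $(g\ell^{1/2},b\ell^{-2})$.

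\begin{lem} \label{gauss}
Let $W$ have type $(g,b)$ and let $w=\chi A(W)$. Then for any $q<\infty$ and $\de>0$
\be \label{gauss1}
\|X_j\|_{L^q}\leq Cg\,2^{(\frac12+\de)j}\hs\|Y_j\|_{L^q}\leq Cg^2(1+b)^\de2^{\de j}
\ee
and hence $\|[w]\|_{L^q}\leq Cg(1+b)^\de$. Suppose further that $W_N$ are fields of a fixed type on a fixed sphere, and that $W_N(f)$ converges in mean square for every $f$. Then $d(w_N,w_{N'})\to0$ in probability as $N,N'\to\infty$.
\end{lem}

\pr We can assume $g=1$ and $q\geq2$.

\prt{I} By (\ref{sob}) the map $F\to\chi A(F)$ is bounded from $\cH$ to $H^1$. So each component $w_a$ has covariance at most $C(1+\De)^{-1}$, and it is supported in $B_4$. Let $Q_j$ project on spherical harmonics of degree at most $2^{j+1}R$, and put $v=Q_jw_a$. Then
\be
\E\,v(x)^2\leq C\big(Q_j(1+\De)^{-1}\big)(x,x)\leq C2^j\hs\E\|v\|^2\leq C\Tr1_{B_4}Q_j\leq C2^{3j}.
\ee
Since $v$ is Gaussian, $\E\|v\|_q^q\leq C2^{j(q/2+2)}$. Only $Q_jw$ contributes to $X_j$, so (\ref{ALT}) gives $\|X_j\|_{L^q}\leq C2^{j(1/2+5/q)}$. We can increase $q$, and the first bound follows.

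\prt{II} Let $S_k=(\vt(2^{-k-1}D)-\vt(2^{-k}D))D^{-1}$. Then $P_{>j}S=\sum_{k>j}S_k+r_j(D)$, where $r_j$ is supported in $|\la|>2^j$ and $|r_j(\la)|\leq C2^j\la^{-2}$. The contribution of $r_j$ to $Y_j$ is at most $C\sum_{k>j}2^{j-2k}\|X_k\|^2$, which is acceptable by part I. For the remaining terms $Y_{j,k}=P_{\leq j}VS_kVP_{\leq j}$ we claim
\be \label{Yjk}
\|Y_{j,k}\|_{L^q}\leq C\min\big(2^{2\de k},\ (1+b)2^{9j}2^{-k/4}\big).
\ee
The sum over $k$ is then at most $C((1+b)2^{9j})^{8\de}$, which gives (\ref{gauss1}) with a new $\de$. The convergence statement follows as well. Indeed $X_j$ and $Y_{j,k}$ are finite matrices whose entries are polynomials in finitely many $W_N(f)$, and our bounds control the tails in $j$ and $k$ uniformly in $N$.

The first bound in (\ref{Yjk}) follows from $\|Y_{j,k}\|\leq C2^{-k}\|X_{k+1}\|^2$. For the second let $|\psi|$ be the $H^3(B_4)$ norm of a spinor, which dominates its $C^1$ norm on $B_4$. We will show that
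\be \label{matrix}
\E|\langle\psi',VS_kV\psi\rangle|^2\leq C(1+b)^22^{-k/2}|\psi|^2|\psi'|^2 .
\ee
By homogeneity the sum of $|\psi|^2$ over an orthonormal basis for the range of $P_{\leq j}$ is at most $C2^{9j}$. So (\ref{matrix}) gives the claim for $q=2$, even in Hilbert-Schmidt norm. It then holds for all $q$, since all moments of a Hilbert space valued Gaussian polynomial of degree two are comparable.

Define $\cL_\psi F=\si(A(F))\chi\psi$. Both $D\cL_\psi$ and $\cL_\psi|p|$ have norm at most $C|\psi|$, and they have values supported in $B_4$. The matrix element in (\ref{matrix}) is $(W,\cQ W)$ with $\cQ=\cL_{\psi'}^*S_k\cL_\psi$. By (\ref{ALT})
\be
\begin{split}
\|\cQ\|_{[2]}&\leq C|\psi||\psi'|\,\|1_{B_4}D^{-2}S_k\|_{[2]}\leq C2^{-3k/2}|\psi||\psi'|\\
\big\||p|\cQ|p|\big\|_{[4]}&\leq C|\psi||\psi'|\,\|1_{B_4}S_k\|_{[4]}\leq C2^{-k/4}|\psi||\psi'| .
\end{split}
\ee
The first line bounds the standard deviation of $(W,\cQ W)$. Its mean is $\Tr\cQ C_W$. By the second line and (\ref{type}) we can replace $C_W$ by $C'$ with an acceptable error.

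\prt{III} Let $A'$ be the Landau potential of the invariant Gaussian field with covariance $C'$, and let $\Sigma=\E\,\si(A')S_k\si(A')$. Then $\Tr\cQ C'=\langle\chi\psi',\Sigma\chi\psi\rangle$. It remains to show that $\Sigma:H^1\to L^2$ has norm at most $C2^{-k}$. This is the reason that no mass counterterm is needed.

By left invariance $S_k\psi(x)=\int s(y)\psi(xy)dy$ and $\E A'_a(x)A'_b(xy)=c_{ab}(y)$. Let $|y|$ be the distance to the identity. Then $|s(y)|\leq C2^{2k}(1+2^k|y|)^{-5}$. Indeed by locality only times $|t|\geq|y|/2$ contribute to $s(y)$ in the Fourier representation of $S_k$. After a smooth cutoff to such times the multiplier is bounded by $C2^{-k}(1+2^k|y|)^{-5}(1+2^{-k}|\la|)^{-4}$, and we sum over the spectrum.

Split $c=c^<+c^>$ according to whether $|p|\leq2^k$ or not. The covariance of $A'$ is at most $|p|^{-2}$, so $\|c^<\|_\infty\leq C2^k$ and $\|c^>\|\leq C2^{-k/2}$. Hence the convolution kernel $\Sigma(y)=\sum c_{ab}(y)\si_as(y)\si_b$ satisfies $\int|\Sigma(y)||y|\,dy\leq C2^{-k}$. Since $\|\psi(\cdot\,y)-\psi\|\leq|y|\|\pa\psi\|$, the constant matrix $\Sigma_0=\int\Sigma(y)dy$ satisfies
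\be
\|(\Sigma-\Sigma_0)\psi\|\leq C2^{-k}\|\psi\|_{H^1}.
\ee
By (\ref{Theta}) we have $\Sigma+\Theta\Sigma\Theta=0$, while $\Theta\Sigma_0\Theta$ is multiplication by $x^{-1}\Sigma_0x$. Take matrix elements between constant spinors. The average of $x^{-1}\Sigma_0x$ is $\frac12\tr\Sigma_0$, so we find $|\Sigma_0+\frac12\tr\Sigma_0|\leq C2^{-k}$. Hence $|\Sigma_0|\leq C2^{-k}$. \done

If $W$ has type $(2e,b)$, scale up and apply the lemma with $\de=1/20$. For a cell of size $\ell$ this gives
\be \label{moments}
\|\sw_\sq\|_{L^q}\leq C_b\,\ell^{2/5}\hs\|\sn_\sq\|_{L^2}\leq C_b\,\ell^5 .
\ee
For the second bound take $q=25$. A cell of size $\ell'$ has $\sw_{\sq'}>c_0$ with probability at most $C_b\ell'^{10}$, and at most $C(\ell/\ell')^3$ such cells meet $\sq$.

\subsection{stability}

We use Talagrand's inequality \cite{Tal96}. Let $\gamma$ be the standard Gaussian measure on $\bbR^n$ and let $\gamma'$ be a probability measure with relative entropy $\Ent(\gamma'|\gamma)$. Then there is a coupling $(\xi,\xi')$ of $\gamma$ and $\gamma'$ with
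\be \label{tal}
\E|\xi-\xi'|^2\leq2\Ent(\gamma'|\gamma).
\ee
It has the following well-known consequence, for integrable functions $G,G'$:
\be \label{tal2}
G'(\xi')\leq G(\xi)+\tfrac12|\xi-\xi'|^2\ \textrm{ for all }\xi,\xi'\hs\Longrightarrow\hs\log\int e^{G'}d\gamma\leq\int G\,d\gamma .
\ee
Indeed by truncation we can assume $G'$ is bounded above. If $d\gamma'$ is proportional to $e^{G'}d\gamma$, then $\log\int e^{G'}d\gamma=\int G'd\gamma'-\Ent(\gamma'|\gamma)$, and (\ref{tal}) applies.

Now sum Lemma \ref{key} over $\sq\in\pi_j$. We use $\sw^3\sh\leq\ell^{4/5}\sw^6+\ell^{-4/5}\sh^2$ and $\sum_\sq\sh_\sq^2\leq C\ell\|h\|^2$, and obtain
\be \label{Uj}
|U_j(W+h)-U_j(W)|\leq\cR_j(W)+C_12^{-j/5}\|h\|^2\hs\cR_j=C\sum_{\sq\in\pi_j}\big(\ell^{4/5}\sw_\sq^6+\sn_\sq\big).
\ee
The constant $C_1$ is independent of $W$. If $W$ has type $(2e,b)$ then by (\ref{moments})
\be \label{Rj}
\E\,\cR_j\leq C_b\,\ell^{-3}\big(\ell^{16/5}+\ell^5\big)\Vol\leq C_b2^{-j/5}\Vol .
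\ee

For an integer $j_0\geq0$ let $\Ga_<(F)=\Tr(\phi_{j_0}(D_A)-\phi_{j_0}(D))$. Define a symmetric operator $K$ and a function $U$ by
\be \label{split}
-\tfrac12(F,KF)=\sum_{j\geq j_0}\Ga_j^{(2)}(eF)\hs U=\Ga_<+\sum_{j\geq j_0}U_j .
\ee
Then $\Ga(eF)=-\frac12(F,KF)+U(eF)$. The operator $K$ is a function of $|p|$. Summing (\ref{quad}) on each eigenspace gives
\be \label{K}
|K|\leq C\min\big(2^{-j_0},|p|^{-1}\big).
\ee
We fix $j_0$, independent of $R$, so that $\|K\|\leq\frac14$ and $C_1\sum_{j\geq j_0}2^{-j/5}\leq(32e^2)^{-1}$. This choice replaces any assumption that $e$ is small.

\begin{lem} \label{stable}
Let $W$ have type $(2e,b)$ and let $\hat U=U(W)-\E\,U(W)$. Let $\hat U_{\geq J}$ be the contribution of the scales $j\geq J$, where $J\geq j_0$. Then
\be
\E\,e^{2\hat U}\leq\exp(C_b\Vol)\hs\E|\hat U_{\geq J}|\leq C_{b,R}\,2^{-J/5}.
\ee
\end{lem}

\pr By Lemma \ref{dos} and Young's inequality
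\be
|\Ga_<(W+h)-\Ga_<(W)|\leq C\sum_{\sq\in\pi_0}\big(1+\sn_\sq+\sh_\sq^{3/2}\big)\leq C\sum_{\sq\in\pi_0}(1+\sn_\sq)+\frac{\|h\|^2}{32e^2}.
\ee
Together with (\ref{Uj}), (\ref{Rj}) this gives $|U(W+h)-U(W)|\leq\cR(W)+(16e^2)^{-1}\|h\|^2$, where $\E\,\cR\leq C_b\Vol$. Write $W=L\xi$ with $\xi$ standard Gaussian and $\|L\|\leq2e$. Then
\be
2U(L\xi')\leq2U(L\xi)+2\cR(L\xi)+\tfrac12|\xi-\xi'|^2 .
\ee
The function $U(L\xi)$ grows at most quadratically, so it is integrable and (\ref{tal2}) gives the first bound. The same argument gives $\E\exp(\pm t\hat U_{\geq J})\leq\exp(C_b\Vol)$ with $t=2^{J/5}/C$, and this implies the second. \done

\subsection{a second cutoff} \label{cutoff}

The cutoff $M_N$ is invariant but it does not respect reflection positivity. We introduce another one which does. Let $\cH_\pm\subset\cH$ be the closure of the forms $da$ with $a\in C_0^\infty(\bbS_\pm)$. Let $\cH_0$ be the orthogonal complement of $\cH_+\oplus\cH_-$. We write $F=F_0+F_++F_-$ accordingly, and put $1_\pm=1_{\bbS_\pm}$.

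If $F$ is odd under $\theta$ then $1_\pm F\in\cH_\pm$. It suffices to see this for $F=da$ with $a$ smooth and odd. Then the tangential part of $a$ vanishes on the equator. Let $\chi_\ep$ be a function of the signed distance to the equator which goes from 0 to 1 between $\ep$ and $2\ep$. The form $d\chi_\ep\wedge a$ is bounded and has shrinking support, so $d(\chi_\ep a)\to1_+da$ in $L^2$. It follows that $\cH_0$ contains no odd forms, so $\theta=1$ on $\cH_0$. Define
\be \label{TN}
T_NF=M_NF_0+1_+M_N(1-\theta)F_++1_-M_N(1-\theta)F_- .
\ee
This operator has finite rank, commutes with $\theta$, preserves $\cH_\pm$, and has norm at most $\sqrt2$. Both $T_N$ and $T_N^*$ converge strongly to the identity.

Let $T$ be either $M_N$ or $T_N$, and let $\nu^T$ be the probability measure proportional to $\exp(\Ga(eTF))d\mu(F)$. With $\xi$ distributed by $\mu$ put
\be \label{FW}
F=(1+T^*KT)^{-1/2}\xi\hs W=eTF .
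\ee
By (\ref{split}), $\nu^T$ is the distribution of $F$ when $\mu$ is reweighted by $e^{\hat U}/\E\,e^{\hat U}$. The next lemma shows that Lemma \ref{stable} applies, so that $\nu^T$ is well defined.

\begin{lem} \label{types}
For $T=M_N$ the field $W$ has type $(2e,0)$. For $T=T_N$ it has type $(2e,C_R)$.
\end{lem}

\pr We have $C_W=e^2T(1+T^*KT)^{-1}T^*\leq4e^2$, and for $T=M_N$ this is invariant. For $T=T_N$ write $M=M_N$ and take $C'=e^2M^2$. Then
\be
e^{-2}(C_W-C')=(T-M)T^*+M(T-M)^*-TT^*KT(1+T^*KT)^{-1}T^* .
\ee
The operators $|p|^{-1}$ and $K$ are in every Schatten class of order greater than 3. So by H\"older's inequality it suffices to bound $\||p|^{-1}(T-M)\|_{[s]}$ for some $s<12/5$.

Now $(T-M)F=\sum_\pm[1_\pm,M](1-\theta)F_\pm$, where $M$ acts on all two-forms. Choose a smooth function $\vp$ with $\|d\vp\|_\infty\leq\ep^{-1}$ and $\|1_+-\vp\|^2\leq C_R\ep$. Since $M=\vt((d+d^*)/N)$, its Fourier representation gives $\|[\vp,M]\|\leq C/(N\ep)$. Let $E_k$ be the projection on $|p|\leq k$, and take $\ep=N^{-2/3}$. For $k\leq N$
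\be
\|E_k[1_+,M]\|_{[2]}\leq C_Rk^{3/2}\big(\ep^{1/2}+(N\ep)^{-1}\big)\leq C_Rk^{7/6}.
\ee
The final bound extends to $k>N$, because the commutator is skew-adjoint and $(1-E_N)[1_+,M](1-E_N)=0$. Interpolation with the operator norm gives $\|E_k(T-M)\|_{[s]}\leq C_Rk^{7/(3s)}$ for $s\geq2$. A dyadic sum now bounds $\||p|^{-1}(T-M)\|_{[s]}$ for every $s>7/3$, and $7/3<12/5$. \done

\subsection{convergence}

\begin{lem} \label{conv}
For $T=M_N$ and for $T=T_N$ the joint distributions and moments of the $F(f)$ under $\nu^T$ converge as $N\to\infty$, to the same limit $\nu_R$. We have $d\nu_R=\varrho\,d\mu_K$, where $\mu_K$ is Gaussian with covariance $(1+K)^{-1}$ and $\varrho\in L^2(\mu_K)$.
\end{lem}

\pr Merge the two sequences of cutoffs into one, and use the same $\xi$ throughout in (\ref{FW}). Since $K$ is compact, $T^*KT\to K$ in norm. So $F(f)$ and $W(f)$ converge in mean square. By Lemma \ref{stable} the weights $e^{\hat U}$ are bounded in $L^2$, and $\E\,e^{\hat U}\geq1$. Hence it suffices to show that $\hat U$ converges in probability. By the second bound in Lemma \ref{stable} we can treat each term of $U$ separately.

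The quadratic form $\Ga_j^{(2)}$ is Hilbert-Schmidt by (\ref{quad}). If $W=L\xi$ then $L^*$ converges strongly, so $\Ga_j^{(2)}(L\,\cdot)$ converges in Hilbert-Schmidt norm. Thus $\Ga_j^{(2)}(W)-\E\,\Ga_j^{(2)}(W)$ converges in mean square.

The other terms have the form $\Tr\eta(D_A)$ with $A=A(W)$ and $\eta\in\cS(\bbR)$. Consider two members $A,A'$ of the sequence. By (\ref{moments}), outside a set of probability $C_R\ell^2$ both have $\sw_\sq\leq c_0$ for every cell of size $\ell$. Call this event $\Omega_\ell$. Let $\zeta$ be a Schwartz function with $\hat\zeta$ supported in $[-1,1]$. After scaling up, locality gives $1_\sq\zeta(D_A)=1_\sq\zeta(D_w)$ with $w=\chi A$. We expand $\zeta$ as in Lemma \ref{trace} and use (\ref{small3}). On $\Omega_\ell$ this gives
\be
\|\zeta(\ell D_A)-\zeta(\ell D_{A'})\|\leq C\|\zeta\|_{\cS}\sum_\sq d(w,w')
\ee
which tends to zero in probability by Lemma \ref{gauss}. By the Stone-Weierstrass theorem the polynomials in the functions $\zeta(\ell\,\cdot)$ are dense in $C_0(\bbR)$. Since $\ell$ is arbitrary, we conclude that $\eta(D_A)$ is Cauchy in probability, in the operator norm, for every $\eta\in C_0(\bbR)$.

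Finally $\Tr(1+D_A^2)^{-5}$ is bounded in $L^2$, by Lemma \ref{dos} and (\ref{moments}). A Schwartz function $\eta$ is the product of two continuous functions which are $\cO((1+\la^2)^{-5})$. In a difference of two such products we estimate one factor in operator norm and the other in trace norm. Hence $\Tr\eta(D_A)$ converges in probability and in $L^1$. \done

\rem The proof shows that the propagators $(\pm iD_A+m)^{-1}$ converge, and they are bounded by $m^{-1}$. So on the sphere the Landau gauge correlation functions containing fermi fields converge as well.

\section{Reflection positivity}

\subsection{the determinant}

\begin{lem} \label{kernel}
Let $H\in\cH$ satisfy $\theta H=H$. Then $\exp\Ga(H+F+\theta F')$ is a positive semidefinite kernel in $F,F'\in\cH_+$.
\end{lem}

\pr By continuity of $\Ga$ we can assume $F=da$ and $F'=da'$ with $a,a'\in C_0^\infty(\bbS_+)$. We can also assume $H=da_0$ with $a_0$ smooth and even.

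\prt{I} Suppose $a_0=0$. We use the notation and results of appendix \ref{A}. By Lemma \ref{glue} the kernel is $e^{\Ga(a)}e^{\Ga(a')}$ times a product of determinants $\det(1-\tau(a)S_m\tau(\theta a')S_m)$. Products of positive semidefinite kernels are positive semidefinite, so it suffices to treat one determinant. By (\ref{Theta}) we have $\tau(\theta a')=\Theta\tau(a')^*\Theta$. Also $\tau(a)=1_+\tau(a)1_+$. So by Lemma \ref{green} there are operators $P,P'\geq0$ such that the determinant is
\be
\det\big(1+\tau(a)P\tau(a')^*P'\big)=\det\big(1+\cZ(a)\cZ(a')^*\big)=\sum_{k\geq0}\Tr\Big(\wedge^k\cZ(a)\ \big(\wedge^k\cZ(a')\big)^*\Big)
\ee
where $\cZ(a)=P'^{1/2}\tau(a)P^{1/2}$. This operator is Hilbert-Schmidt, since $\vp P\vp$ has a smooth kernel for $\vp\in C_0^\infty(\bbS_+)$. The right side is a sum of inner products, so it is positive semidefinite.

\prt{II} A point on the line has zero $H^{1/2}$ capacity. So there are smooth even functions $0\leq\chi_k\leq1$, equal to one near the equator, with $\chi_k\to0$ in $H^{1/2}$. Now $(1-\chi_k)a_0=b+\theta b$ with $b\in C_0^\infty(\bbS_+)$, so part I applies to $a+b$ and $a'+b$. It remains to show that $\Ga(A-\chi_ka_0)\to\Ga(A)$ for smooth $A$.

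We use the decomposition (\ref{split}). The quadratic part is continuous on $H^{1/2}$ by (\ref{K}). The potentials converge in $L^6$, so $\Ga_<$ and each $U_j$ converge. The potentials are also uniformly bounded. After scaling up from size $\ell$, their restrictions to $B_3$ have $L^6$ norm $\cO(\ell)$. So (\ref{small2}) with $w=0$ gives $U_j=\cO(\ell^{-3}\ell^4)$ for large $j$, uniformly in $k$. Hence the sum over $j$ converges as well. \done

\subsection{the measure}

\begin{lem} \label{RP}
The measure $\nu_R$ is $O(4)$ invariant and reflection positive for every reflection.
\end{lem}

\pr Invariance follows from Lemma \ref{conv} with $T=M_N$. So it suffices to treat $\theta$, and for this we use $T=T_N$. Under $\mu$ the fields $F_0$, $F_+$, and $F_+'=\theta F_-$ are independent, and the last two have the same distribution. Let $G$ be a bounded continuous function of finitely many $F(f)$ with $f$ supported in $\bbS_+$. Such $f$ are orthogonal to $\cH_-$, so $G(F)=G(F_0,F_+)$ and $G(\theta F)=G(F_0,F_+')$. Thus $\int\overline{G(\theta F)}G(F)\,d\nu^T$ is a positive multiple of
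\be
\E\Big[\overline{G(F_0,F_+')}\,G(F_0,F_+)\exp\Ga\big(eM_NF_0+eTF_++\theta\,eTF_+'\big)\Big].
\ee
For fixed $F_0$ this is nonnegative by Lemma \ref{kernel}. Let $N\to\infty$, and then extend to $G\in L^2(\nu_R)$ by density. \done

\subsection{Gaussian domination}

The bound (\ref{dom}) is an analog of the infrared bound of Fr\"ohlich, Simon, and Spencer \cite{FSS76}. The usual proof is by repeated reflections of a torus. On the sphere we use random reflections instead, an idea taken from the theory of rearrangements \cite{BF13}, \cite{BCD15}.

\begin{lem} \label{domination}
Let $\Lambda(f)=\log\int e^{F(f)}d\nu_R-\frac12\|f\|^2$. Then $\Lambda(f)\leq0$ for all $f\in L^2$.
\end{lem}

\pr Since $\varrho\in L^2(\mu_K)$, the function $\Lambda$ is continuous and is bounded above on bounded sets. So we can assume $f$ is smooth.

\prt{I} For a hemisphere $H$ let $\vp_H$ be the folding map, which is the identity on $H$ and the reflection on the opposite hemisphere $H'$. The Schwarz inequality for the positive form of Lemma \ref{RP} gives $2\Lambda(f)\leq\Lambda(\vp_H^*f)+\Lambda(\vp_{H'}^*f)$. Let $H_1,H_2,\dots$ be independent and uniformly distributed. Iterating we have
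\be \label{fold}
\Lambda(f)\leq\E\,\Lambda(\Psi_n^*f)\hs\Psi_n=\vp_{H_1}\circ\cdots\circ\vp_{H_n}.
\ee
The maps $\Psi_n$ are piecewise isometries with Lipschitz constant one.

We claim that the diameter of the image of $\Psi_n$ tends to zero in probability. Reversing the order of composition does not change the distribution. In the reversed order the distance $d_n$ between the images of two given points is non-increasing. A fold strictly decreases the distance when its mirror separates the points. So the expected decrease in one step is a continuous function of $d_n$ which is positive for $d_n>0$. The expected decreases are summable, and hence $d_n\to0$ almost surely. Applying this to a finite net proves the claim.

\prt{II} By (\ref{fold}) it now suffices to show that $\limsup\Lambda(f_n)\leq0$ whenever $f_n=\Psi_n^*f$ and the $\Psi_n$ are deterministic maps of this kind whose images have diameters tending to zero. The $f_n$ are uniformly bounded, and they tend weakly to zero. To see this write $f=\sum f_{\al\beta}\,dy_\al\wedge dy_\beta$ in the coordinates of $\bbR^4$. The functions $f_{\al\beta}\circ\Psi_n$ are asymptotically constant. Also $d\Psi_{n,\al}\wedge d\Psi_{n,\beta}=d((\Psi_{n,\al}-c_n)\,d\Psi_{n,\beta})$, where the constants $c_n$ can be chosen so that $\Psi_{n,\al}-c_n\to0$ uniformly.

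Let $f_n'$ be $(1+K)^{-1}$ applied to the projection of $f_n$ on $\cH$. If $\varrho'$ is a bounded continuous function of finitely many $F(f)$, then
\be
\int\varrho'(F)e^{F(f_n)}d\mu_K=e^{\frac12(f_n,f_n')}\int\varrho'(F+f_n')\,d\mu_K .
\ee
The last integral tends to $\int\varrho'd\mu_K$. Since $K$ is compact, $(f_n,f_n')\leq\|f_n\|^2+o(1)$. Approximating $\varrho$ by such $\varrho'$ in $L^2(\mu_K)$ gives $\limsup\Lambda(f_n)\leq0$. \done

Lemmas \ref{conv}, \ref{RP}, and \ref{domination} together prove Theorem \ref{thm1}.

\section{The infinite volume limit}

\subsection{uniform estimates}

The bound (\ref{dom}) gives compactness, but it does not exclude a trivial limit. For that we need two more estimates uniform in $R$. In this section $T=M_N$, so $b=0$.

\begin{lem} \label{couple}
There is an $O(4)$ invariant coupling $F=F^{\rm G}+u$, where $F$ has distribution $\nu_{R,N}$ and $F^{\rm G}$ is Gaussian with covariance $(1+M_NKM_N)^{-1}$, such that for every $X\subset\bbS_R$
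\be \label{u}
\E\|1_Xu\|^2+\E\|1_XM_Nu\|^2\leq C|X| .
\ee
\end{lem}

\pr The weight $e^{\hat U}/\E\,e^{\hat U}$ depends on finitely many coordinates of $\xi$. By Jensen's inequality and Lemma \ref{stable} its entropy is at most $\log\E\,e^{2\hat U}\leq C\Vol$. Then (\ref{tal}) and (\ref{FW}) give a coupling with $\E\|u\|^2\leq C\Vol$. Apply one uniformly distributed element of $O(4)$ to both fields. The marginals are unchanged, and the left side of (\ref{u}) becomes proportional to $|X|$. \done

For a measure $\nu$ let $\nu^h$ be the distribution of $F+h$. Recall that
\be \label{var}
\Ent(\nu^h|\nu)=\sup_G\Big(\int G\,d\nu^h-\log\int e^Gd\nu\Big).
\ee
It is enough to take bounded continuous functions $G$ of finitely many $F(f)$ with $f$ smooth. So upper bounds on this entropy pass to limits.

\begin{lem} \label{shift}
Let $h\in\cH$ be smooth and supported in a ball of radius $r\geq1$. Then for $\beta=2$ and for $\beta=7/4$
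\be \label{shift1}
\Ent(\nu_R^h|\nu_R)\leq\tfrac12\|h\|^2+Cr^3\|h\|_\infty^\beta .
\ee
\end{lem}

\pr Put $F'=eM_NF$ and $h'=eM_Nh$. Since $\Ga$ and $\nu_{R,N}$ are even, the formula for a Gaussian shift gives
\be \label{shift2}
\Ent(\nu_{R,N}^h|\nu_{R,N})=\tfrac12\|h\|^2-\tfrac12\int\Big(\Ga(F'+h')+\Ga(F'-h')-2\Ga(F')\Big)\,d\nu_{R,N}.
\ee
We estimate the second difference cell by cell. For a cell of size $\ell\leq1$ let $\ka_\sq=\ell^2\sup_{B_8(\sq)}|h'|$. Apply Lemma \ref{dos} to the cells which meet $B_2(\sq)$, with $W=eM_NF^{\rm G}$ and with the shift $eM_Nu+sh'$, $|s|\leq1$. By (\ref{moments}) and (\ref{u})
\be \label{shift3}
\int\cN_\ell\big(B_2(\sq),F'+sh'\big)\,d\nu_{R,N}\leq C\big(1+\ka_\sq^{3/2}\big).
\ee
If $\ka_\sq\geq1$ this bounds the contribution of $\Ga(\sq,\cdot)$ to (\ref{shift2}) by $C\ka_\sq^{3/2}$. If $\ka_\sq\leq1$ scale up. By (\ref{gauge}) $h'$ has a potential on $B_3$ with $\|a\|_\infty\leq C\ka_\sq$. Then (\ref{second}) and (\ref{shift3}) bound the contribution by $C\ka_\sq^2$. In either case it is at most $C\ka_\sq^\beta$.

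The rest of $\Ga$ comes from $\phi_0=\sum_{j<0}\eta_j$. With $t=2^{-j}$ we have $\|\eta_j\|_{\cS}\leq Ct^Ce^{-mt/4}$. We split $\Tr\eta_j(D_A)$ over the cells of $\pi_0$ and repeat the argument, replacing $\ka_\sq$ by $\ka=\sup_{B_{10t}(\sq)}|h'|$. On $B_{3t}(\sq)$ there is a potential with $\|a\|_\infty\leq Ct\ka$. (If $3t>R$ then $B_{10t}(\sq)$ is the whole sphere and we use the Landau gauge.) The contribution is therefore at most $Ct^Ce^{-mt/4}\ka^\beta$. The sum of these over $j<0$ and $\sq\in\pi_0$ is at most $C\sum_{\sq\in\pi_0}\ka_\sq^\beta$.

Altogether the integral in (\ref{shift2}) is bounded by
\be
C\sum_{j\geq0}\sum_{\sq\in\pi_j}\ka_\sq^\beta\leq C\sum_{j\geq0}2^{(3-2\beta)j}\Big(r^3\|h\|_\infty^\beta+\Vol\,\|M_Nh-h\|_\infty^\beta\Big).
\ee
The series converges since $\beta>3/2$, and the last term vanishes as $N\to\infty$. \done

\subsection{the axioms}

We begin the proof of Theorem \ref{thm2} with the limit and item 1.

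\prt{I} In stereographic coordinates the metric of $\bbS_R$ is $\Omega^2dx^2$ with $\Omega=(1+|x|^2/4R^2)^{-1}$. From now on $F(f)$ is the Euclidean pairing. It equals the spherical pairing with $\Omega f$, and the spherical norm of $\Omega f$ is at most the Euclidean norm of $f$. So (\ref{dom}) holds for all $f\in L^2(\bbR^3)$. In particular $\int F(f)^2d\nu_R\leq\|f\|^2$, so the characteristic functionals are equicontinuous on $L^2$ and a subsequence converges. By Minlos' theorem the limit is a measure $\nu_\infty$ on closed tempered two-forms. By (\ref{dom}) the moments converge and the limit again satisfies (\ref{dom}).

Rotations and reflections fixing the origin are symmetries of every $\nu_R$, and planes through the origin are great spheres. So $\nu_\infty$ is $O(3)$ invariant and reflection positive. A translation is the limit, in $C^1$ on compact sets, of rotations of $\bbS_R$. By equicontinuity $\nu_\infty$ is also translation invariant.

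\prt{II} Next we pass to pure phases, as in \cite{Fro76}. Let $\cI$ be the algebra of translation invariant events. It is generated, up to null sets, by the limits of the averages of $e^{iF(f)}$ over translations in large cubes, where $f$ runs through a countable dense subset of $C_0^\infty$. Let $\om(F)$ be the collection of these limits. Then $\sP$ is the distribution of $\om$, and $\nu_\om$ is the conditional measure.

By the mean ergodic theorem the cubes can be taken inside a half space. So $\cI$ is measurable with respect to the field in any half space. A reflection thus acts on $L^2(\cI)$ as a positive operator with square one, that is as the identity. Reflections generate the Euclidean group, so the whole group acts trivially on $\cI$. Hence conditioning on any event in $\cI$ preserves invariance and reflection positivity.

Let $f\in C_0^\infty$ and $G=\min(e^{F(f)},k)$. By (\ref{dom}) a product of $n$ well separated translates of $G$ has expectation at most $e^{n\|f\|^2/2}$. Average the translates over $n$ separated large cubes. In the limit we get $\int(\int G\,d\nu_\om)^nd\sP\leq e^{n\|f\|^2/2}$. Letting $n\to\infty$ and then $k\to\infty$ gives (\ref{dom}) for almost every $\nu_\om$. We need only countably many $f$, by Fatou's lemma. With this bound, invariance and reflection positivity also reduce to countably many conditions. So they hold for almost every $\nu=\nu_\om$.

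Consider the translations acting on the orthogonal complement of the constants in $L^2(\nu)$. Their spectral measure has no atom at zero, and its class of null sets is rotation invariant. So it is equivalent to a finite rotation invariant measure on $\bbR^3-\{0\}$. The Fourier transform of such a measure vanishes at infinity, and the same is true for any measure absolutely continuous with respect to it. Hence $\nu$ is mixing.

Finally (\ref{dom}) and H\"older's inequality give
\be \label{growth}
\int|F(f_1)\cdots F(f_n)|\,d\nu\leq C^n\sqrt{n!}\ \|f_1\|\cdots\|f_n\| .
\ee
The theorem of Osterwalder and Schrader \cite{OS} concerns a sequence of tempered distributions which is symmetric, Euclidean covariant, reflection positive, and clustering, and whose $n$-th member is bounded by $C^n(n!)^C$ times a product of fixed Schwartz norms. It says that at non-coinciding points these are the Schwinger functions of a Wightman theory with a unique vacuum. We have checked all the hypotheses, so item 1 is proved.

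\subsection{the current}

In Lemma \ref{couple} let $N\to\infty$ and then $R\to\infty$ along further subsequences. The marginals are equicontinuous on $L^2$ at each stage, so the argument of part I above applies to the joint distribution. We get a translation invariant coupling $F=F^{\rm G}+u$, in which $F$ has distribution $\nu_\infty$ and $F^{\rm G}$ is Gaussian with covariance at most 2. By Fatou's lemma, applied in an orthonormal basis of $L^2(X)$, we still have $\E\|1_Xu\|^2\leq C|X|$.

The field $F^{\rm G}$ has a bounded spectral density and so is ergodic. Hence it is independent of the invariant variable $\om(F)$. Now condition on $\om$. For almost every $\om$ we get a translation invariant coupling of $\nu=\nu_\om$ with the same Gaussian field:
\be \label{couple2}
F=F^{\rm G}+u\hs\E\|1_Xu\|^2=C_\om|X| .
\ee

We have $\|a^\ell\|^2=\ell\|a\|^2$ and $\|da^\ell\|^2=\ell^{-1}\|da\|^2$. So $u(da^\ell)$ is $\cO(\ell)$ in mean square, while $F^{\rm G}(da^\ell)$ is $\cO(\ell^{-1/2})$. Replacing $F$ by $F^{\rm G}$ in the two point function thus costs $\cO(\ell^{1/2})$. On the sphere $(1+K)^{-1}=1-K+K(1+K)^{-1}K$, and $\|Kda\|\leq C\|a\|$ by (\ref{K}). Since $\Omega\to1$ we find that for any $a_1,a_2\in C_0^\infty$
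\be \label{short}
\int F(da_1^\ell)F(da_2^\ell)\,d\nu=\ell^{-1}(da_1,da_2)-(da_1^\ell,Kda_2^\ell)+\cO(\ell^{1/2})
\ee
where the middle term is computed on $\bbS_R$, for $R$ in our subsequence and large enough depending on $\ell$. This term is $\cO(1)$.

Now let the supports be disjoint, so that the first term vanishes. The middle term, with its sign, is the mixed second derivative of $\Ga-\Ga_<$ at zero in the directions $ea_1^\ell$ and $ea_2^\ell$. By (\ref{pert}) the contribution of $\Ga_<$ is $\cO(\ell)$. By Lemma \ref{glue} the contribution of $\Ga$ is
\be \label{loop}
n_fe^2\sum_\pm\Tr\Big(\si(a_1^\ell)(\pm iD+m)^{-1}\si(a_2^\ell)(\pm iD+m)^{-1}\Big).
\ee
As $R\to\infty$ the coefficients of $D$ converge smoothly on compact sets to those of $-i\si\cdot\nabla$, and $C_0^\infty$ is a core for the latter. So the resolvents converge strongly. By elliptic regularity their kernels converge locally uniformly off the diagonal. The limits are $(\mp\si\cdot\nabla+m)\,e^{-m|z|}/(4\pi|z|)$. By scaling, the limit $\ell\to0$ in (\ref{loop}) is the limit $m\to0$, in which the kernels become $\pm\si(z)/(4\pi|z|^3)$. Since
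\be
\tr\big(\si_\mu\,\si(z)\,\si_\nu\,\si(-z)\big)=2\big(\de_{\mu\nu}|z|^2-2z_\mu z_\nu\big)
\ee
we obtain (\ref{JJ}). This proves item 2.

\subsection{the photon}

By Euclidean invariance, $dF=0$, and (\ref{dom}), the covariance of $\nu$ on closed forms is a multiplier $c(|p|)$ with $0\leq c\leq1$. The component $F_{12}$ is even under the reflection of $x_0$, and it has spectral density $(p_1^2+p_2^2)\,c(|p|)/|p|^2$. The first factor does not affect supports in $x_0$, and it can be absorbed in the test functions. So $c(|p|)/|p|^2$ is a reflection positive, Euclidean invariant scalar covariance. By the K\"all\'en-Lehmann representation (\cite{GJ87}, section 6.2) it equals $\int(|p|^2+s)^{-1}d\rho_0(s)$ for a positive measure $\rho_0$ on $[0,\infty)$. There is no contact term since $c(|p|)/|p|^2$ is integrable in $p_0$. This is (\ref{KL}) with $Z=\rho_0(\{0\})$.

Taking $a_1=a_2$ in (\ref{short}) shows that $c(p)\to1$ as $p\to\infty$, so $\rho_0$ has mass one. If $Z=1$ then $c=1$, and the left side of (\ref{JJ}) would vanish for all $a_1,a_2$. Hence $Z<1$.

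It remains to show $Z>0$. Let $h=da\neq0$ with $a\in C_0^\infty$ supported in a ball of radius $r\geq1$. The bound (\ref{shift1}) passes to $\nu_\infty$. Since $\om(F+h)=\om(F)$, the chain rule for entropy gives
\be \label{chain}
\int\Ent(\nu_\om^{th}|\nu_\om)\,d\sP(\om)=\Ent(\nu_\infty^{th}|\nu_\infty)\leq\tfrac12t^2\|h\|^2+Cr^3t^\beta\|h\|_\infty^\beta .
\ee
On the other hand, taking $G=sF(h)$ in (\ref{var}),
\be \label{lower}
\Ent(\nu_\om^{th}|\nu_\om)\geq st\|h\|^2-\log\int e^{sF(h)}d\nu_\om .
\ee
Let $v_\om(h)=(h,c(|p|)h)$, which is positive. Put $s=t\|h\|^2/v_\om(h)$, take $\beta=2$, divide by $t^2$, and let $t\to0$. By Fatou's lemma
\be
\int\frac{\|h\|^4}{2v_\om(h)}\,d\sP(\om)\leq\tfrac12\|h\|^2+Cr^3\|h\|_\infty^2 .
\ee
Now replace $h$ by $L^{-3/2}h(x/L)$ and $r$ by $Lr$. The right side is unchanged, while $v_\om\to Z\|h\|^2$ as $L\to\infty$. Hence $\int Z^{-1}d\sP<\infty$, and $Z>0$ almost surely. This proves item 3.

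\subsection{interaction}

\prt{I} We use (\ref{chain}) once more, now with $\beta=7/4$ and $t\to\infty$. By (\ref{lower}) with $s=t$ and (\ref{dom}), the integrand is at least $\frac12t^2\|h\|^2$. If $\nu_\om$ is Gaussian then (\ref{lower}) gives the better bound $\frac12t^2\|h\|^4/v_\om(h)$. Here $v_\om(h)<\|h\|^2$ because $Z<1$. So if the Gaussian phases had positive probability, the left side of (\ref{chain}) would be at least $(\frac12\|h\|^2+\ep)t^2$ for some $\ep>0$. This is false for large $t$. Hence almost every $\nu_\om$ is not Gaussian.

\prt{II} We must still exclude the possibility that $\nu=\nu_\om$ fails to be Gaussian only at coinciding points. Let $\nu'$ be the Gaussian measure with the same covariance. Suppose the Wightman field is generalized free. Then $\nu$ and $\nu'$ have the same moments for smooth test forms with disjoint supports.

Cut $f\in C_0^\infty$ by parallel planes into $k$ pieces $f_i$ with $\|f_i\|^2=\|f\|^2/k$. By (\ref{growth}) and approximation, any product of distinct $F(f_i)$ has the same mean under $\nu$ and $\nu'$. Consider the power sums $p_n=\sum_iF(f_i)^n$. By (\ref{growth}) we have $\|p_n\|_{L^q}=\cO(k^{1-n/2})$ for $n\geq2$ and all $q$, under both measures.

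For a Gaussian field with bounded covariance $C_0$ the variance of $p_2$ is $2\sum_{i,j}(f_i,C_0f_j)^2=\cO(k^{-1})$, by Bessel's inequality. Also $\sum_iu(f_i)^2\leq k^{-1}\|f\|^2\|1_{\mathrm{supp}f}\,u\|^2$. So by (\ref{couple2}), under both measures $p_2-\E\,p_2\to0$ in $L^1$, and hence in every $L^q$. The mean $\E\,p_2$ is the same for both, and along a subsequence it has a limit.

By Newton's identities, $\sum F(f_{i_1})\cdots F(f_{i_n})$ over distinct indices is a polynomial in $p_1,\dots,p_n$ which is monic of degree $n$ in $p_1=F(f)$. As $k\to\infty$ it converges in $L^1$ to a monic polynomial of degree $n$ in $F(f)$, the same one for both measures. By induction on $n$ all moments of $F(f)$ agree. Hence $\nu=\nu'$, contrary to part I. This proves item 4 and finishes the proof of Theorem \ref{thm2}. \done

\appendix

\section{Identities for determinants and propagators} \label{A}

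Fix a sign $\pm$, which we suppress in the notation. For a smooth potential $a$ define
\be
V(a)=\pm i\si(a)\hs\cD_a=\pm iD_a+m\hs S_m=\cD_0^{-1}
\ee
and
\be
\tau(a)=\big(1+V(a)S_m\big)^{-1}V(a)=V(a)-V(a)\cD_a^{-1}V(a).
\ee

\begin{lem} \label{glue}
If $a_1,a_2$ are smooth and have disjoint supports then
\be
\exp\big(\Ga(a_1+a_2)-\Ga(a_1)-\Ga(a_2)\big)=\prod_\pm\det\big(1-\tau(a_1)S_m\tau(a_2)S_m\big)^{n_f}.
\ee
\end{lem}

\pr Replace $a_1$ by $sa_1$. Both sides are one at $s=0$, so we compare logarithmic derivatives. Let $\cK_i=V(a_i)S_m$. The operator in the determinant is
\be
E(s)=(1+s\cK_1)^{-1}(1+s\cK_1+\cK_2)(1+\cK_2)^{-1}=1-s(1+s\cK_1)^{-1}\cK_1\cK_2(1+\cK_2)^{-1}.
\ee
It is invertible. Also $\cK_1\cK_2$ is trace class, because $S_m$ has a smooth kernel off the diagonal. Conjugating $E'E^{-1}$ by $1+s\cK_1$ we find
\be \label{glue1}
\frac{d}{ds}\log\det E(s)=\Tr\Big(V(a_1)\big(\cD_{sa_1+a_2}^{-1}-\cD_{sa_1}^{-1}\big)\Big).
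\ee
On the other hand
\be \label{glue2}
\frac{d}{ds}\Tr\big(\phi_j(D_{sa_1+a_2})-\phi_j(D_{sa_1})\big)=\Tr\Big(\si(a_1)\big(\phi_j'(D_{sa_1+a_2})-\phi_j'(D_{sa_1})\big)\Big).
\ee
By locality the operator on the right is independent of $j$ once $2^{-j}$ is less than the distance between the supports. So it equals its norm limit. By (\ref{phi}), $\phi_j'(\la)$ converges uniformly to $2n_f\la/(\la^2+m^2)=n_f\sum_\pm\pm i(\pm i\la+m)^{-1}$. Hence for large $j$ the expression (\ref{glue2}) is $n_f$ times the sum of (\ref{glue1}) over the two signs. \done

The last lemma is reflection positivity for the free Dirac propagator. For similar arguments see \cite{JR08}.

\begin{lem} \label{green}
The operators $P'=\pm1_+\Theta S_m1_+$ and $P=\mp1_+S_m\Theta1_+$ are nonnegative.
\end{lem}

\pr Let $\zeta$ be a spinor in $C_0^\infty(\bbS_+)$ and $\psi=S_m\zeta$. By (\ref{Theta}) we have $\cD_0^*\Theta\psi=\Theta\zeta$, which vanishes on $\bbS_+$. Integrate by parts on $\bbS_+$ and use $\Theta=\si(n)$ on the boundary. This gives
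\be
\langle\zeta,\Theta S_m\zeta\rangle=\int_{\bbS_+}\langle\cD_0\psi,\Theta\psi\rangle=\pm\int_{\pa\bbS_+}\langle\si(n)\psi,\Theta\psi\rangle=\pm\int_{\pa\bbS_+}|\psi|^2 .
\ee
Thus $P'\geq0$. Since $S_m\Theta=\Theta S_m^*$, and $S_m^*$ is the propagator for the opposite sign, we also have $P\geq0$. \done

\end{document}
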